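\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\SLC}{\mathcal{SLC}_0}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\hth}{\widehat\theta_n}
\newcommand{\bth}{\bar\theta_n}
\newcommand{\hJ}{\widehat J}
\newcommand{\hR}{\widehat R}
\newcommand{\hS}{\widehat S}
\newcommand{\hG}{\widehat G}
\newcommand{\hh}{\widehat h}
\newcommand{\hps}{\widehat\psi}

\title{Efficiency of maximum likelihood location estimation\\ for symmetric log-concave densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
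\maketitle

\begin{abstract}
We study estimation of the center of an unknown symmetric log-concave density. \citet{laha19} proved that the joint maximum likelihood estimator (MLE) has error $O_p(n^{-2/5})$, and conjectured that it is $\sqrt n$-consistent and efficient whenever the Fisher information is finite. We prove this conjecture with no further assumption. It follows from a finite-sample linear expansion of the MLE, with universal constants, that holds for every symmetric log-concave density, including those with infinite information. The expansion also shows that the MLE attains the two-point testing rate for each such density, and that its mean squared error is within a universal factor of that of the best equivariant estimator that knows the density. The ratio tends to one when the information is finite, and also in boundary cases such as the triangular density. Finally, we prove that the untruncated one-step estimator based on the partial MLE is efficient. Neither estimator has a tuning parameter.
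\end{abstract}

\noindent\textbf{Keywords:} log-concave, symmetric location model, semiparametric efficiency, maximum likelihood, one-step estimator.

\section{Introduction}

Let $\SLC$ be the class of upper semicontinuous log-concave densities on $\RR$ that are symmetric about $0$. We observe independent random variables $X_1,\dots,X_n$, $n\ge2$, with density
\[
f_0=g_0(\cdot-\theta_0),\qquad \theta_0\in\RR,\quad g_0\in\SLC,
\]
and wish to estimate $\theta_0$ without knowing $g_0$. We write $\mathcal I\in(0,\infty]$ for the Fisher information for location, and $\mathcal P_0$ for the submodel in which $\mathcal I<\infty$.

When $\mathcal I<\infty$, not knowing $g_0$ costs nothing asymptotically. Following \citet{stein}, estimators with asymptotic variance $\mathcal I^{-1}$ were constructed by \citet{eden}, \citet{beran}, \citet{sacks} and \citet{stone}. All of them need tuning. \citet{laha19} proposed to avoid this by log-concave maximum likelihood. She showed that one-step estimators with a fixed truncation level are $\sqrt n$-consistent and nearly efficient, and that the joint MLE has error $O_p(n^{-2/5})$. She conjectured that the MLE and the untruncated one-step estimators are efficient throughout $\mathcal P_0$. Later, \citet{laha21} obtained full efficiency for one-step estimators whose truncation level tends to zero slowly, assuming a Lipschitz score. To our knowledge, both conjectures have remained open, and even $\sqrt n$-consistency of the MLE in $\mathcal P_0$ was not known.

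A second line of work seeks finite-sample guarantees that allow $\mathcal I=\infty$. \citet{glp} obtain bounds in terms of a smoothed Fisher information, and \citet{kxz} adapt to many compactly supported densities up to logarithmic factors. \citet{cv} attain Le Cam's two-point testing rate for every $g_0\in\SLC$, again up to logarithmic factors. \citet{wg} remove these factors, and cover the larger class of symmetric unimodal densities with monotone hazard rate. Their estimator takes the confidence level as an input, and its guarantee is sharp up to a universal constant.

We show that, on $\SLC$, the MLE meets the goals of both lines of work.

\subsubsection*{The MLE}
Our main result, Theorem~\ref{thm:mle}, is a finite-sample linear expansion of the MLE that is valid for every $g_0\in\SLC$. It implies efficiency throughout $\mathcal P_0$. It also gives the two-point rate without logarithmic loss and without knowledge of the confidence level, and it gives the exact asymptotic risk for some densities with $\mathcal I=\infty$. The same argument yields a chi-squared limit for the profile likelihood ratio.

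\subsubsection*{The one-step estimator}
Theorem~\ref{thm:os} shows that the untruncated one-step estimator based on the partial MLE is efficient throughout $\mathcal P_0$. For this choice of density estimator, it removes both the truncation in \citet{laha19,laha21} and the smoothness assumption in \citet{laha21}.

\medskip
Section~\ref{sec:est} defines the estimators and shows that the MLE is a signed-rank estimator. Section~\ref{sec:asy} states the results and matching lower bounds, and Section~\ref{sec:disc} discusses them. All proofs are in Section~\ref{sec:proofs}.

\subsection{Preliminaries and notation}

The letters $c,C$ denote positive universal constants that may change from line to line, and $O(\cdot)$ hides only such constants. The empirical measure is $\Pn$. Put $\psi_0=\log g_0$, $h=2g_0$ and $S(x)=\int_x^\infty h$, and let $R:(0,2)\to\RR$ be the inverse of $S$. Thus $P(|X_1-\theta_0|>R(u))=u$ for $u\le1$. The density-quantile function is
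\[
J(u)=h(R(u)),\qquad 0<u\le1 .
\]
We have $R'=-1/J$ and $J'=-\psi_0'\circ R$ almost everywhere. Hence $J$ belongs to the class $\cJ$ of positive, non-decreasing, concave functions on $(0,1]$; compare \citet[Proposition A.1]{bobkov}. For $K\in\cJ$ we set $K(0)=0$, even if $K(0+)>0$.

For $0<s\le1$, define the truncated score
\[
\varphi_s(x)=\begin{cases}-\psi_0'(x),&|x|<R(s),\\ \operatorname{sign}(x)J(s)/s,&|x|\ge R(s).\end{cases}
\]
It is bounded by $J(s)/s$, and under $g_0$ it has mean zero and variance $I(s)$, where
\[
I(s)=\frac{J(s)^2}{s}+\int_s^1J'(u)^2\,du,\qquad
r(s)=\sqrt{\frac{s}{I(s)}},\qquad
\rho(s)=\frac{J(s)^2}{sI(s)}\in(0,1].
\]
Here $r$ will be the rate of convergence, and $\rho(s)$ is the share of $I(s)$ that comes from the extreme fraction $s$ of the distribution. These quantities enter only the analysis. We abbreviate
\[
I_n=I(1/n),\qquad r_n=r(1/n)=(nI_n)^{-1/2},\qquad \rho_n=\rho(1/n),\qquad \gamma=1/240.
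\]
If $\mathcal I<\infty$, then $J(0+)=0$ and $\mathcal I=\int_0^1J'^2$, so $J(s)^2/s\le\int_0^sJ'^2\to0$ as $s\to0$. Therefore
\begin{equation}\label{eq:finite}
I_n\to\mathcal I\quad\text{and}\quad\rho_n\to0\qquad\text{for every }f_0\in\mathcal P_0 .
\end{equation}

\section{Estimators}\label{sec:est}

For $\theta\in\RR$, let $Y_1\ge\dots\ge Y_n$ be the ordered values of $|X_i-\theta|$, and let $\epsilon_1,\dots,\epsilon_n\in\{-1,1\}$ be the signs of the corresponding $X_i-\theta$. Ties and the sign of zero are resolved arbitrarily. We assume that the $X_i$ are distinct, which holds almost surely. Then $Y_1>0$, and at most two of the $Y_k$ share a value.

We use the following facts from \citet[Theorems 2.1(C) and 2.2(C)]{dw}. The likelihood $\prod_ig(X_i-\theta)$ has a unique maximizer $\exp(\hps_\theta)$ over $g\in\SLC$. The function $\hps_\theta$ is piecewise linear with finitely many knots on $[-Y_1,Y_1]$, and is $-\infty$ elsewhere. Moreover,
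\begin{equation}\label{eq:char}
\frac1n\sum_i\Delta(X_i-\theta)\le\int\Delta\, e^{\hps_\theta}
\end{equation}
for every $\Delta:\RR\to\RR$ such that $\hps_\theta+t\Delta$ is even, closed and concave for some $t>0$. We write $\hJ_\theta\in\cJ$ for the density-quantile function of $\exp(\hps_\theta)$.

\subsection{One-step estimator}

Given a preliminary estimator $\bth$, the density $\exp(\hps_{\bth})$ is the partial MLE of \citet{laha19}. The untruncated one-step estimator is
\[
\tilde\theta_n=\bth-\frac{1}{n\widehat{\mathcal I}_n}\sum_i\hps_{\bth}'(X_i-\bth),\qquad
\widehat{\mathcal I}_n=\frac1n\sum_i\hps_{\bth}'(X_i-\bth)^2 .
\]
At an interior knot, the derivative may be any value between the one-sided derivatives. At $\pm Y_1$ it may be any value between zero and the derivative from inside.

\subsection{Maximum likelihood estimator (MLE)}

The profile log-likelihood, with a convenient additive constant, is
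\[
\ell_n(\theta)=\log2+\frac1n\sum_i\hps_\theta(X_i-\theta).
\]
It attains its maximum \citep[Theorem 1]{laha19}, and $\hth$ denotes any measurable choice of maximizer. For $K\in\cJ$, put
\[
D(\theta,K)=\sum_{k=1}^n\Big\{K\Big(\frac kn\Big)-K\Big(\frac{k-1}n\Big)\Big\}Y_k,\qquad
W(\theta,K)=\sum_{k=1}^n\Big\{K\Big(\frac kn\Big)-K\Big(\frac{k-1}n\Big)\Big\}\epsilon_k .
\]
These are a rank dispersion of the kind introduced by \citet{jaeckel} and its signed-rank statistic. The weights are non-negative and non-increasing in $k$. So $D(\theta,K)$ is the maximum, over all orderings and signs, of the corresponding weighted sums of $\pm(X_i-\theta)$. In particular, $D(\cdot,K)$ is convex with subgradient $-W(\cdot,K)$. Also, $D(\theta,K)=\sum_kK(k/n)(Y_k-Y_{k+1})$ with $Y_{n+1}=0$, so $D$ is non-decreasing in $K$.

\begin{proposition}\label{prop:dual}
For every $\theta$,
\[
\ell_n(\theta)=1+\max_{K\in\cJ}\Big\{\int_0^1\log K(u)\,du-D(\theta,K)\Big\},
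\]
and the maximum is attained at $\hJ_\theta$. Consequently, $\hth$ minimizes $D(\cdot,\hJ_{\hth})$.
\end{proposition}

Thus the MLE is a signed-rank estimator in the sense of \citet{hl}, with scores determined by the fitted density.

\section{Asymptotic properties}\label{sec:asy}

In limit statements that assume $\rho_n\to0$, the density $g_0$ may depend on $n$.

\subsection{Asymptotic properties of the one-step estimator}

\begin{theorem}\label{thm:os}
Suppose that $\rho_n\to0$ and $\bth-\theta_0=O_p(r_n)$. Then $\widehat{\mathcal I}_n/I_n\to_p1$ and $(\tilde\theta_n-\theta_0)/r_n\to_dN(0,1)$. In particular, for every $f_0\in\mathcal P_0$ and every $\sqrt n$-consistent $\bth$,
\[
\widehat{\mathcal I}_n\to_p\mathcal I\qquad\text{and}\qquad\sqrt n(\tilde\theta_n-\theta_0)\to_dN(0,\mathcal I^{-1}).
\]
\end{theorem}

\subsection{Asymptotic properties of the MLE}

\begin{theorem}\label{thm:mle}
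For every $g_0\in\SLC$, $n\ge2$ and $0<s\le1$, with probability at least $1-Ce^{-cns}$, we have $|\hth-\theta_0|\le r(s)$ and
\[
\Big|\hth-\theta_0-\frac1{nI(s)}\sum_{i=1}^n\varphi_s(X_i-\theta_0)\Big|\le C\rho(s)^\gamma\,r(s).
\]
\end{theorem}

\begin{corollary}\label{cor:mle}
The following hold for every $g_0\in\SLC$ and $n\ge2$.
\begin{enumerate}
\item[(A)] With $\Phi$ the standard normal distribution function,
\[
\sup_x\big|P\big(\sqrt{nI_n}(\hth-\theta_0)\le x\big)-\Phi(x)\big|\le C\rho_n^{\gamma/2}.
\]
\item[(B)] $E(\hth-\theta_0)^2\le(1+C\rho_n^{\gamma/2})/(nI_n)$.
\item[(C)] For $1\le t\le cn$, with probability at least $1-Ce^{-t}$,
\[
|\hth-\theta_0|\le\big\{1+C\rho(t/n)^\gamma\big\}\sqrt{\frac{2t}{nI(t/n)}} .
\]
\item[(D)] If $\rho_n\to0$, then $2n\{\ell_n(\hth)-\ell_n(\theta_0)\}\to_d\chi^2_1$.
\end{enumerate}
In particular, by \eqref{eq:finite},
\[
\sqrt n(\hth-\theta_0)\to_dN(0,\mathcal I^{-1})\qquad\text{for every }f_0\in\mathcal P_0 .
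\]
\end{corollary}

The next proposition gives matching lower bounds, even when $g_0$ is known. Its proof uses standard Hellinger arguments. A related description of the two-point rate, through dyadic quantile gaps, is due to \citet{wg}. Let $V_n(g_0)$ be the smallest mean squared error of a translation equivariant estimator that may use $g_0$, that is, the risk of the Pitman estimator.

\begin{proposition}\label{prop:lower}
Let $g_0\in\SLC$. For $0<s\le1/2$, every estimator $\check\theta$ satisfies
\[
\max_{\theta\in\{0,r(s)\}}P_\theta\big(|\check\theta-\theta|\ge r(s)/2\big)\ge\tfrac14e^{-4ns}.
\]
Moreover, $nI_nV_n(g_0)\ge\max\{1/50,\,1-5\rho_n^{1/5}\}$.
\end{proposition}

Together with Corollary~\ref{cor:mle}(B), this gives an oracle inequality.

\begin{corollary}\label{cor:oracle}
For every $g_0\in\SLC$ and $n\ge2$,
\[
E(\hth-\theta_0)^2\le(1+C\rho_n^{\gamma/2})\,V_n(g_0).
\]
\end{corollary}

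\begin{example}
Let $g_0(x)\propto(1-|x|)^\beta$ on $[-1,1]$, with $\beta\ge0$. Then $J(u)=(1+\beta)u^{\beta/(1+\beta)}$. For $\beta>1$ the information is finite and the MLE is efficient. For $\beta<1$ the MLE has the optimal rate $n^{-1/(1+\beta)}$, which is $1/n$ for the uniform density. For the triangular density, $\beta=1$, we have $I_n=4+\log n$ and $\rho_n=4/I_n\to0$. Hence $\sqrt{n\log n}\,(\hth-\theta_0)\to_dN(0,1)$, and the risk of the MLE is asymptotically that of the Pitman estimator.
\end{example}

\section{Discussion}\label{sec:disc}

The main obstacles to analyzing these estimators are that the estimated score is hard to control in the tails, and that the support of the fitted density moves with $\theta$. Proposition~\ref{prop:dual} removes the second obstacle, since every $K\in\cJ$ lives on the same interval. For the first, Lemma~\ref{lem:stab} below shows that the relative error of $\hJ_\theta(u)$ decays like a power of $nu$. The errors from different dyadic scales can then be summed without a logarithmic loss. Related results for the unconstrained log-concave MLE are the uniform rates on compact intervals of \citet{dr} and the tail consistency results of \citet{rd}.

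We have not tried to optimize the exponent $\gamma$ or the constants, so the bounds are not numerically informative at moderate $n$. Theorem~\ref{thm:os} does not cover the untruncated one-step estimators that \citet{laha19} builds by symmetrizing the unconstrained log-concave MLE. We also do not treat misspecified models.

\section{Proofs}\label{sec:proofs}

By translation we may take $\theta_0=0$. We begin with some elementary facts.

Every $K\in\cJ$ satisfies $0\le K'(u)\le K(u)/u$. Hence $\log(K/J)$ is a $1$-Lipschitz function of $\log u$. There is a measure $\nu_K$ on $(0,1]$ such that
\begin{equation}\label{eq:rep}
K(u)=K(0+)+\int(u\wedge v)\,\nu_K(dv),\qquad \nu_K([u,1])=K'(u-)\le K(u)/u .
\end{equation}
Let $K^s\in\cJ$ equal $uK(s)/s$ on $[0,s]$ and $K$ on $[s,1]$. Then $K^s\le K$. The measure $\nu_{K^s}$ is carried by $[s,1]$, has mass $K(s)/s$, and agrees with $\nu_K$ on $(s,1]$. By Fubini's theorem,
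\begin{equation}\label{eq:sym}
\int K_1^a\,d\nu_{K_2^b}=\int_0^1(K_1^a)'(K_2^b)'=\int K_2^b\,d\nu_{K_1^a},\qquad\int J^s\,d\nu_{J^s}=I(s).
\end{equation}

The function $m(u)=u/J(u)$ is non-decreasing, and $m(u/2)\ge m(u)/2$. For $0<v\le u\le1$,
\begin{equation}\label{eq:m}
(1-v/u)\,m(u)\le R(v)-R(u)\le m(u)\log(u/v).
\end{equation}
Also, $\psi_0$ is Lipschitz with constant $1/m(u)$ on $[-R(u),R(u)]$.

Since $I'(s)=-\{J(s)/s-J'(s)\}^2\ge-J(s)^2/s^2$, the function $I$ is non-increasing and $sI(s)$ is non-decreasing. Further, $I(s)\le J(s)^2/s^2$, so $\rho(s)\ge s$. For $1\le t\le1/s$ it follows that
\begin{equation}\label{eq:I}
1-t\rho(s)\le\frac{I(ts)}{I(s)}\le1,\qquad \sqrt t\le\frac{r(ts)}{r(s)}\le t,\qquad\rho(ts)\le t^2\rho(s).
\end{equation}
For $u\ge s$ we have both $J(u)^2\le uI(u)\le uI(s)$ and $J(u)\le uJ(s)/s$. Interpolating gives
\begin{equation}\label{eq:J}
J(u)\le\sqrt{uI(s)}\,\{\rho(s)u/s\}^\beta,\qquad s\le u\le1,\quad0\le\beta\le1/2 .
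\end{equation}

For $0<u\le1$, put
\[
Q_\theta(u)=Y_{\lceil nu\rceil},\qquad G_\theta(u)=\int_0^uQ_\theta=D(\theta,\cdot\wedge u),\qquad B_\theta(u)=W(\theta,\cdot\wedge u).
\]
Then $D(\theta,K^s)=\int G_\theta\,d\nu_{K^s}$ and $W(\theta,K^s)=\int B_\theta\,d\nu_{K^s}$. For $0<u<2$, put
\[
Z^\pm(u)=\Pn1\{\pm X>R(u)\}-u/2,\qquad M=Z^+-Z^-,
\]
with $Z^\pm(0)=0$. Almost surely, $\int M\,d\nu_{J^s}=\Pn\varphi_s$.

For $1/n\le\sigma\le s\le1$, let $\cE(\sigma,s)$ be the event on which
\begin{align}
|Z^\pm(w)-Z^\pm(v)|&\le C_0\sqrt{\sigma(w-v+\sigma)}\,\log(e+w/\sigma)\qquad(0\le v\le w<2),\label{eq:E1}\\
\Pn(|X|-R(s))_+&\le4s\,m(s),\label{eq:E2}\\
|\Pn\varphi_s|&\le3\sqrt{\sigma I(s)}.\label{eq:E3}
\end{align}
Here $C_0$ is the universal constant of Lemma~\ref{lem:event}. On this event,
\begin{equation}\label{eq:M}
|M(w)-M(v)|\le C(\sigma/s)^{1/3}\sqrt{s(w-v+s)}\,\log(e+w/s).
\end{equation}
Lemmas~\ref{lem:event} and~\ref{lem:int}, in Section~\ref{sec:add}, use only the facts above.

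\subsection{Proof of Proposition~\ref{prop:dual}}

Fix $\theta$, and let $\hh,\hS,\hR,\hJ$ be the analogues of $h,S,R,J$ for $\exp(\hps_\theta)$. Put $\hG(u)=\int_0^u\hR$. There are a finite set $\Xi\subset[0,Y_1)$ and weights $w_\xi>0$ such that
\begin{equation}\label{eq:knots}
\hps_\theta(x)=\hps_\theta(0)-\sum_{\xi\in\Xi}w_\xi(|x|-\xi)_+\quad(|x|\le Y_1),\qquad
\nu_{\hJ}=\sum_{\xi\in\Xi}w_\xi\,\delta_{\hS(\xi)} .
\end{equation}
For $y\ge0$, let $T(y)=n^{-1}\sum_k(Y_k-y)_+$ and $\widehat T(y)=\int_y^\infty\hS$. Taking $\Delta=-(|x|-y)_+$ in \eqref{eq:char} gives $\widehat T\le T$. For $y\in\Xi$ the opposite sign is also allowed, so equality holds there.

Now $G_\theta(u)=\min_{y\ge0}\{uy+T(y)\}$, and likewise for $\hG$ and $\widehat T$. Hence
\begin{equation}\label{eq:Gle}
\hG\le G_\theta\quad\text{on }(0,1].
\end{equation}
If $\xi\in\Xi$ and $\tau=\hS(\xi)$, then $\xi$ minimizes $\tau y+\widehat T(y)$, so it also minimizes $\tau y+T(y)$. Therefore
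\begin{equation}\label{eq:touch}
\hG(\tau)=G_\theta(\tau),\qquad\#\{k:Y_k>\xi\}\le n\tau\le\#\{k:Y_k\ge\xi\}.
\end{equation}
For $\tau<1$, the second statement says that $Q_\theta(\tau+)\le\hR(\tau)\le Q_\theta(\tau)$.

Since $\hR(0+)=Y_1$, \eqref{eq:rep} and \eqref{eq:Gle} give, for $K\in\cJ$,
\[
D(\theta,K)=K(0+)Y_1+\int G_\theta\,d\nu_K\ge K(0+)Y_1+\int\hG\,d\nu_K=\int_0^1K/\hJ .
\]
Equality holds for $K=\hJ$ by \eqref{eq:touch}. As $1+\log x\le x$, we get $1+\int\log K-D(\theta,K)\le\int\log\hJ$, with equality at $K=\hJ$. Finally, \eqref{eq:knots} and $T=\widehat T$ on $\Xi$ give $\ell_n(\theta)=\int_0^{Y_1}\hh\log\hh=\int_0^1\log\hJ$. \qed

\subsection{The fitted density and the signed ranks}

\begin{lemma}\label{lem:stab}
There is a universal $A_0\ge2$ with the following property. If $A_0\sigma\le s\le1/A_0$, then on $\cE(\sigma,s)$, for all $|\theta|\le r(s/A_0)$, the function $K=\hJ_\theta$ satisfies
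\begin{equation}\label{eq:stab}
\Big|\log\frac{K(u)}{J(u)}\Big|\le C\Big(\frac su\Big)^{1/27},\qquad s\le u\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Keep the notation of the previous proof. Put $q=\hJ/J$, $\eta(u)=(s/u)^{1/3}/20$ and $\kappa(u)=(s/u)^{1/9}$. By \eqref{eq:J}, $|\theta|\le m(u)\sqrt{s/(A_0u)}$ for $u\ge s$. So for large $A_0$, Lemma~\ref{lem:event} and \eqref{eq:E2} give
\begin{equation}\label{eq:H}
|Q_\theta-R|\le\eta m\ \text{ on }[s,1],\qquad\int_0^s\{Q_\theta(u)-R(s)\}_+\,du\le5s\,m(s).
\end{equation}
Below, $A$ is a sufficiently large universal constant, and $A_0$ is chosen last.

\emph{Step 1: accuracy next to a knot.} Let $\tau\ge As/2$, with $\tau=1$ or $\tau\in\hS(\Xi)$. We claim that
\begin{equation}\label{eq:step1}
|\log q|\le C\kappa(\tau)\quad\text{and}\quad|\hR-R|\le C\kappa(\tau)m(\tau)\qquad\text{on }[\tau/2,\tau].
\end{equation}
Define measures on $(0,\tau]$ by $\mu([u,\tau])=Q_\theta(u)-\hR(\tau)$ and $\widehat\mu(du)=du/\hJ(u)$. They have the same total mass, and
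\[
\int(u\wedge v)\,(\mu-\widehat\mu)(du)=(G_\theta-\hG)(v\wedge\tau).
\]
This is non-negative by \eqref{eq:Gle}, and it vanishes at every atom $v$ of $\nu_{\hJ}$ by \eqref{eq:touch}. Hence, by \eqref{eq:rep}, the function $H=J^s-\hJ$ satisfies $\int H\,d(\mu-\widehat\mu)\ge0$. By \eqref{eq:H}, the part of this integral over $(0,s)$ is at most
\[
\int_{(0,s)}J^s\,d\mu+\int_{(0,s)}\hJ\,d\widehat\mu=\frac1{m(s)}\int_0^s\{Q_\theta(u)-Q_\theta(s)\}\,du+s\le7s .
\]
Put $E=Q_\theta-R$ and $E_\tau=\hR(\tau)-R(\tau)$. Then $|E_\tau|\le\eta(\tau)m(\tau)$: this follows from \eqref{eq:touch} and \eqref{eq:H} if $\tau<1$, and $E_1=0$. Let $\chi=q+1/q-2$, which equals $H(1/\hJ-1/J)$ on $[s,\tau]$. Integration by parts gives
\[
\int_s^\tau\chi\le7s+\int_{[s,\tau]}H\,\Big(d\mu-\frac{du}{J}\Big)=7s+H(s)E(s)-H(\tau)E_\tau+\int_s^\tau H'E .
\]
On $[s,\tau]$, both $|H|$ and $u|H'|$ are at most $(1+q)J$. Also, $q$ and $\eta$ vary by a factor of at most $2$ on each of $[s,2s]$ and $[\tau/2,\tau]$. The last three terms therefore total at most $9\int_s^\tau\eta(1+q)$. Since $1+q\le3+\chi$ and $9\eta<1/2$, we conclude that
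\[
\int_s^\tau\chi\le C\tau(s/\tau)^{1/3}.
\]
For $u\in[\tau/2,\tau]$, let $z=1\wedge|\log q(u)|$. On $[ue^{-z/2},u]$ the Lipschitz property gives $\chi\ge\log^2q\ge z^2/4$. Thus $z^3\le C(s/\tau)^{1/3}$, which is the first bound in \eqref{eq:step1} when $A$ is large. The second follows by integrating $(\hR-R)'=(1-1/q)/J$ from $\tau$.

\emph{Step 2: a lower bound for the density.} We claim that
\begin{equation}\label{eq:step2}
\hh(R(u))\ge\{1-C\kappa(u)\}J(u),\qquad0<u\le1 .
\end{equation}
After enlarging $C$, it suffices to consider $u\ge As$. Put $x=R(u)$. By \eqref{eq:m} and \eqref{eq:H}, $x<Q_\theta(u/2)\le Y_1$. Let $\xi$ be the largest point of $\Xi\cup\{0\}$ in $[0,x]$, and let $\tau=\hS(\xi)$. Then $\tau\ge u/2$ by \eqref{eq:touch}, so Step~1 applies.

Let $\xi'=\hR(\tau/2)$. By \eqref{eq:m} and \eqref{eq:step1}, for large $A$,
\[
\xi'-\xi\ge m(\tau)/4,\qquad\xi'\le R(\tau/4),\qquad x-\xi\le m(\tau)\{1+\log_+(\tau/u)\}.
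\]
The function $F=\log(\hh/h)$ satisfies
\[
F(\hR(v))=\log q(v)+\psi_0(R(v))-\psi_0(\hR(v)),\qquad \tau/2\le v\le\tau,
\]
and $\psi_0$ is $4/m(\tau)$-Lipschitz on $[0,R(\tau/4)]$. So $|F|\le C\kappa(\tau)$ on $[\xi,\xi']$. This proves \eqref{eq:step2} if $x\le\xi'$. Otherwise, note that $F$ is convex on $[\xi,x]$, because $\hps_\theta$ is affine there. Extrapolating from $\xi$ and $\xi'$ gives
\[
F(x)\ge-C\kappa(\tau)\{1+\log_+(\tau/u)\}\ge-C\kappa(u),
\]
and \eqref{eq:step2} follows.

\emph{Step 3: a two-sided bound.} Integrating \eqref{eq:step2} against $du/J$ gives $\hS(R(u))\ge u\{1-C\kappa(u)\}$. Choose a universal $A'$ such that $C\kappa(u)\le1/2$ for $u\ge A's$. For such $u$, let $u'=u\{1+2C\kappa(u)\}$. If $u'\le1$, then $\hS(R(u'))\ge u$. So in all cases
\[
\hR(u)\ge R(u'\wedge1)\ge R(u)-2C\kappa(u)m(u).
\]
For $v<A's$, monotonicity of $\hR$ and \eqref{eq:m} then give $R(v)-\hR(v)\le m(A's)\{1+\log(A's/v)\}$. Hence $\int_0^u(R-\hR)_+\le Cu\kappa(u)m(u)$ for $u\ge A's$. On the other hand, \eqref{eq:Gle} and \eqref{eq:H} give
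\[
\int_0^u(\hR-R)\le\int_0^u(Q_\theta-R)\le Cu\kappa(u)m(u).
\]
It follows that $\int_0^u|\hR-R|\le Cu\kappa(u)m(u)$.

Again let $z=1\wedge|\log q(u)|$. On $[ue^{-z/2},u]$, an interval of length at least $czu$, the derivative $(\hR-R)'=(1-1/q)/J$ has constant sign and modulus at least $cz/J(u)$. Thus $\int_0^u|\hR-R|\ge cz^3u\,m(u)$, and so $z\le C\kappa(u)^{1/3}$. This proves \eqref{eq:stab} for $u\ge A''s$, with $A''$ universal. Take $A_0\ge A''$. The Lipschitz property extends the bound to $[s,A''s]$.
\end{proof}

The next lemma is an expansion in the style of \citet{bahadur}.

\begin{lemma}\label{lem:rank}
On $\cE(\sigma,s)$, for all $\theta\in\RR$ and $\sigma\le u\le1$,
\begin{align}
|B_\theta(u)-M(u)+\theta J(u)|&\le C\big\{\theta^2J(u)^2/u+\sigma^{3/5}u^{2/5}\big\},\label{eq:B}\\
G_\theta(u)-G_0(u)&\ge c|\theta|\min\{|\theta|J(u),u\}-\theta M(u)-C|\theta|\sigma^{3/5}u^{2/5}.\label{eq:G}
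\end{align}
\end{lemma}

\begin{proof}
Put $L=\log(e+u/\sigma)$ and $\delta=|\theta|/m(u)+L\sqrt{\sigma/u}$. We show that the left side of \eqref{eq:B} is $O(\delta^2u+L\sqrt{\sigma\delta u})$. This suffices, because
\[
L\sqrt{\sigma\delta u}\le\delta^2u+\sigma^{2/3}u^{1/3}L^{4/3},\qquad\delta^2u\le2\theta^2J(u)^2/u+2\sigma L^2 .
\]
If $\delta$ exceeds a small constant, the bound follows from $|B_\theta(u)|\le u$ and $|M(u)|+|\theta|J(u)\le C\delta u$.

Otherwise, let $y=Q_\theta(u)$. By Lemma~\ref{lem:event}, the points $y\pm\theta$ are within $C\delta m(u)\le m(u)/2$ of $R(u)$. They thus lie in $[-R(u/2),R(u/2)]$, where $\psi_0$ is $2/m(u)$-Lipschitz. So $h=J(u)\{1+O(\delta)\}$ between these three points, and $v=S(y+\theta)$ and $w=S(y-\theta)$ satisfy
\[
|v-u|+|w-u|\le C\delta u,\qquad(w-v)/2=\theta J(u)+O(\delta^2u).
\]
Counting the observations with $X_i-\theta>y$ and those with $X_i-\theta<-y$ gives
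\[
B_\theta(u)=Z^+(v)-Z^-(w)-(w-v)/2+O(1/n).
\]
Now apply \eqref{eq:E1}, noting that $\delta u\ge\sigma\ge1/n$. This proves \eqref{eq:B}.

For $\vartheta>0$, let $\vartheta'=\vartheta\wedge\{m(u)/(2C)\}$, with $C$ as in \eqref{eq:B}. Since $B_\vartheta(u)$ is non-increasing in $\vartheta$,
\[
B_\vartheta(u)\le B_{\vartheta'}(u)\le M(u)-\vartheta'J(u)/2+C\sigma^{3/5}u^{2/5}.
\]
Insert this in $G_\theta(u)-G_0(u)=-\int_0^\theta B_\vartheta(u)\,d\vartheta$ to get \eqref{eq:G} for $\theta>0$. The case $\theta<0$ is symmetric.
\end{proof}

From now on, let $\Gamma(s)=\rho(s)^\gamma\sqrt{sI(s)}=\rho(s)^\gamma r(s)I(s)$.

\begin{lemma}\label{lem:local}
If $A_0\sigma\le s\le1/A_0$, then on $\cE(\sigma,s)$, for all $|\theta|\le r(s/A_0)$ and $|\vartheta|\le r(s)$,
\[
\big|W(\vartheta,\hJ_\theta)-\Pn\varphi_s+\vartheta I(s)\big|\le C\Gamma(s).
\]
\end{lemma}

\begin{proof}
The function $K=\hJ_\theta$ satisfies \eqref{eq:stab}. Since $K-K^s$ has total variation at most $2K(s)\le CJ(s)\le C\Gamma(s)$, we may replace $W(\vartheta,K)$ by $\int B_\vartheta\,d\nu_{K^s}$.

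Let $U=M-\vartheta J^s$. By \eqref{eq:B} and \eqref{eq:J}, $|B_\vartheta-U|\le C\sqrt{su}\,(s/u)^{1/10}$ on $[s,1]$. So Lemma~\ref{lem:int}(A) allows us to replace $B_\vartheta$ by $U$. By the Cauchy--Schwarz inequality, $|\vartheta|\{J^s(w)-J^s(v)\}\le\sqrt{s(w-v)}$. This and \eqref{eq:M} show that Lemma~\ref{lem:int}(B) applies to $cU$. We may thus replace $\nu_{K^s}$ by $\nu_{J^s}$. Finally, $\int U\,d\nu_{J^s}=\Pn\varphi_s-\vartheta I(s)$.
\end{proof}

\subsection{Proof for the one-step estimator}

Let $\zeta_s=\sqrt{n/I(s)}\,\Pn\varphi_s$. It has mean $0$ and variance $1$. Since $|\varphi_s|\le J(s)/s$, the Berry--Esseen theorem gives
\begin{equation}\label{eq:BE}
\sup_x|P(\zeta_s\le x)-\Phi(x)|\le C\sqrt{\rho(s)/(ns)} .
\end{equation}

\subsubsection*{Proof of Theorem~\ref{thm:os}}
Take $t=\log(1/\rho_n)\to\infty$ and $s=t/n\le t\rho_n\to0$. By \eqref{eq:I},
\[
I(s)/I_n\to1,\qquad\Gamma(s)=o(I_nr_n),\qquad nJ(s)^2\le t^2\rho_nI_n=o(I_n),\qquad r(s/A_0)/r_n\to\infty .
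\]
With probability tending to one, $\cE(s/A_0,s)$ occurs and $|\bth|\le r(s/A_0)$. We work on this event, with $\theta=\bth$ and $K=\hJ_\theta$.

By \eqref{eq:touch}, $\nu_K$ has no atom below $1/n$. So the largest slope $a^*=K'(0+)=\sum_\xi w_\xi$ satisfies $a^*\le nK(1/n)\le nK(s)\le CnJ(s)$.

Write $-\hps_\theta'(\epsilon_kY_k)=\epsilon_ka_k$ with $0\le a_k\le a^*$, choosing $\epsilon_k$ suitably if $Y_k=0$. Put $a(u)=a_{\lceil nu\rceil}$. By \eqref{eq:knots} and \eqref{eq:touch}, a knot $\xi$ contributes $w_\xi$ to both $a$ and $K'$ on $((k-1)/n,k/n)$ if $Y_k>\xi$, and contributes to neither if $Y_k<\xi$. At most two indices have $Y_k=\xi$, and at most two are affected by the convention at $\pm Y_1$. Hence $\int_0^1|a-K'|\le4a^*/n$.

Lemma~\ref{lem:local} now gives
\[
\frac1n\sum_k\epsilon_ka_k=W(\bth,K)+O(J(s))=\Pn\varphi_s-\bth I(s)+o(I_nr_n).
\]
Next, $|\int a^2-\int K'^2|\le8(a^*)^2/n$, and the integrals of $K'^2$ and $((K^s)')^2$ over $(0,s)$ are at most $nK(s)^2$. By Lemma~\ref{lem:int}(C),
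\[
\widehat{\mathcal I}_n=\int_0^1a^2=\int_0^1((K^s)')^2+O(nJ(s)^2)=I_n\{1+o(1)\}.
\]
Since $\bth=O_p(r_n)$, these two displays yield $\tilde\theta_n/r_n=\zeta_s+o_p(1)$. The theorem follows from \eqref{eq:BE} and \eqref{eq:finite}. \qed

\subsection{Proofs for the MLE}

\subsubsection*{Proof of Theorem~\ref{thm:mle}}
Write $\theta=\hth$ and $K=\hJ_\theta$. For $0<a\le1$ we have $\int\log(K/K^a)\le\int_0^a\log(a/u)\,du=a$ and $D(\theta,K^a)\le D(\theta,K)$. By Proposition~\ref{prop:dual},
\[
1+\int\log K^a-D(0,K^a)\le\ell_n(0)\le\ell_n(\theta)\le1+a+\int\log K^a-D(\theta,K^a).
\]
Thus
\begin{equation}\label{eq:basic}
\int(G_\theta-G_0)\,d\nu_{K^a}\le a\qquad\text{for all }0<a\le1 .
\end{equation}
We use this inequality to rule out large values of $|\theta|$. Below, $\alpha$ and $\lambda$ are small universal constants. We choose $\alpha$ first, and then $\lambda\le\min(\alpha,1/A_0)$.

\emph{Step 1: if $s\le1/A_0$, then on $\cE(\lambda s,s)$ we cannot have $r(s/A_0)/2\le|\theta|\le r(s/A_0)$.}
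Suppose otherwise. Then $K$ satisfies \eqref{eq:stab}, and $r(s)/(2A_0)\le|\theta|\le r(s)$. We integrate \eqref{eq:G}, with $\sigma=\lambda s$, against $\nu=\nu_{K^{\alpha s}}$.

By \eqref{eq:J}, $\min\{|\theta|J(u),u\}\ge|\theta|J^s(u)$ for all $u$. Since $K\ge cJ$ on $[s,1]$, \eqref{eq:sym} shows that the first term of \eqref{eq:G} contributes at least
\[
c\theta^2\int J^s\,d\nu=c\theta^2\int K\,d\nu_{J^s}\ge c\theta^2I(s)\ge c_1s ,
\]
where $c_1$ does not depend on $\alpha$ or $\lambda$.

For the other terms, note that $|M(u)|+\sigma^{3/5}u^{2/5}\le C\lambda^{1/3}s$ on $[0,s]$, by \eqref{eq:M}. The measures $\nu$ and $\nu_{K^s}$ agree on $(s,1]$, and each has mass at most $CJ(s)/(\alpha s)$. Replacing $\nu$ by $\nu_{K^s}$ therefore changes the integrals of $M$ and of $\sigma^{3/5}u^{2/5}$ by at most $C\lambda^{1/3}\sqrt{sI(s)}/\alpha$. By Lemma~\ref{lem:int}, \eqref{eq:M} and \eqref{eq:E3},
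\[
\Big|\int M\,d\nu_{K^s}\Big|+\int\sigma^{3/5}u^{2/5}\,d\nu_{K^s}\le|\Pn\varphi_s|+C\lambda^{1/3}\Gamma(s)\le C\lambda^{1/3}\sqrt{sI(s)} .
\]
Since $|\theta|\sqrt{sI(s)}\le s$, inequality \eqref{eq:basic} with $a=\alpha s$ gives $c_1-C\lambda^{1/3}/\alpha\le\alpha$. This is false if $\alpha<c_1/2$ and $\lambda$ is small.

\emph{Step 2: with $b=1/(2A_0^2)$, on $\cE(\lambda,1)$ we cannot have $|\theta|\ge b/J(1)$.}
Suppose otherwise. Since $J(u)\ge uJ(1)$, \eqref{eq:G} and \eqref{eq:M} give, for $u\ge\alpha$ and small $\lambda$,
\[
G_\theta(u)-G_0(u)\ge|\theta|u\,(cb-C\lambda^{1/3}/\alpha)\ge cb|\theta|u/2 .
\]
So \eqref{eq:basic} with $a=\alpha$ yields $cb|\theta|K(1)/2\le\alpha$. But by \eqref{eq:Gle} and \eqref{eq:E2},
\[
\frac1{2K(1)}\le\int_0^1\frac{u\,du}{K(u)}=\hG(1)\le G_\theta(1)\le|\theta|+\frac4{J(1)}\le(1+4/b)|\theta| .
\]
These inequalities are incompatible if $\alpha$ is small.

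\emph{Step 3: conclusion.} First let $s\le1/A_0$. We may assume $\lambda ns\ge1$, since otherwise the claim is vacuous for large $C$. Intersect $\cE(\lambda,1)$ with the events $\cE(\lambda2^js,2^js)$ over all $j\ge0$ such that $2^js\le1/A_0$. By Lemma~\ref{lem:event}, the intersection has probability at least $1-Ce^{-\lambda ns}$.

By \eqref{eq:I}, consecutive intervals excluded in Step~1 meet, and the last one reaches $r(b)\ge br(1)=b/J(1)$. Hence $|\theta|\le r(s/A_0)<r(s)$ on the intersection. Since $\theta$ minimizes $D(\cdot,K)$, we have $W(\vartheta,K)\ge0$ for $\vartheta<\theta$ and $W(\vartheta,K)\le0$ for $\vartheta>\theta$. Letting $\vartheta\to\theta$ from both sides in Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:score}
|\Pn\varphi_s-\theta I(s)|\le C\Gamma(s),
\end{equation}
which is the required expansion.

For $s>1/A_0$, use the bound $|\theta|\le r(1/A_0)\le r(s)$ just proved. The expansion is then trivial, because $\rho(s)\ge1/A_0$ and $|\varphi_s|/I(s)\le r(s)/s\le A_0r(s)$. \qed

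\subsubsection*{Proof of Corollary~\ref{cor:mle}}
Let $\Delta_n=\hth/r_n$, and let $c_*\le1$ be a valid value of $c$ in Theorem~\ref{thm:mle}. That theorem and \eqref{eq:I} give $P(|\Delta_n|>t)\le Ce^{-c_*t}$ for $1\le t\le n$. Since $\hth$ minimizes a dispersion $D(\cdot,K)$, we have $|\hth|\le\max_i|X_i|$. Also, $P(|X_1|>x)\le e^{-xJ(1)}$ by \eqref{eq:m}, and $r_n\ge1/(nJ(1))$. So $P(|\Delta_n|>t)\le\min(Ce^{-c_*n},ne^{-t/n})$ for $t>n$. It follows that $E\Delta_n^4\le C$.

In proving (A) and (B) we may therefore assume that $\rho_n$ is small. Take $t=c_*^{-1}\log(1/\rho_n)$ and $s=t/n\le t\rho_n\le1/A_0$. By Theorem~\ref{thm:mle} and \eqref{eq:I}, outside an event of probability $C\rho_n$,
\[
\Delta_n=\sqrt{I_n/I(s)}\,\zeta_s+O(\rho_n^{\gamma/2}),\qquad\text{where }I_n/I(s)=1+O(t\rho_n).
\]
Part (A) follows from \eqref{eq:BE}. Part (B) follows from $E\zeta_s^2=1$, using the fourth-moment bound on the exceptional event.

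For (D), keep this $s$ and work on the event of Step~3 above. By Proposition~\ref{prop:dual}, with $\theta=\hth$,
\[
\int_0^\theta W(\vartheta,\hJ_0)\,d\vartheta\le\ell_n(\theta)-\ell_n(0)\le\int_0^\theta W(\vartheta,\hJ_\theta)\,d\vartheta .
\]
By Lemma~\ref{lem:local}, both integrals equal $\theta\Pn\varphi_s-\theta^2I(s)/2+O(s\rho(s)^\gamma)$. With \eqref{eq:score}, this gives $2n\{\ell_n(\theta)-\ell_n(0)\}=\zeta_s^2+O(t\rho(s)^\gamma)=\zeta_s^2+o(1)$.

For (C), take $s=t/(c_*n)$. If $\rho(t/n)\ge c_*/2$, use $|\hth|\le r(s)\le r(t/n)/c_*$. Otherwise, Bernstein's inequality gives $|\Pn\varphi_s|\le\sqrt{2tI(s)/n}+J(s)$ with probability at least $1-2e^{-t}$. Since $J(s)/I(s)=\sqrt{\rho(s)}\,r(s)$, the claim follows from Theorem~\ref{thm:mle} and \eqref{eq:I}. \qed

\subsubsection*{Proof of Proposition~\ref{prop:lower}}
Write $\sqrt{g_0}=(\sqrt{g_0}-a)_++(\sqrt{g_0}\wedge a)$, where $a^2=J(s)/2$. The first summand is absolutely continuous, and its derivative has squared $L_2$ norm at most $I(s)/4$. The second takes values in $[0,a]$ and has total variation $2a$. So for $\delta=br(s)$ with $b>0$,
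\begin{equation}\label{eq:hell}
\big\|\sqrt{g_0(\cdot-\delta)}-\sqrt{g_0}\big\|_2\le\frac\delta2\sqrt{I(s)}+\sqrt{\delta J(s)}=\sqrt s\,\Big\{\frac b2+\sqrt b\,\rho(s)^{1/4}\Big\}.
\end{equation}
Let $p_0$ and $p_\delta$ be the joint densities of the sample under locations $0$ and $\delta$. For $b=1$ and $s\le1/2$,
\[
\int p_0\wedge p_\delta\ge\frac12\Big(\int\sqrt{p_0p_\delta}\Big)^2\ge\frac12(1-9s/8)^{2n}\ge\frac12e^{-4ns}.
\]
The two error probabilities sum to at least this, which proves the first claim.

Now let $\check\theta$ be equivariant with mean squared error $V<\infty$, and let $\bar\mu$ be the average of its means under $p_0$ and $p_\delta$. By the Cauchy--Schwarz inequality,
\[
\delta=\int(\check\theta-\bar\mu)(p_\delta-p_0)\le2\sqrt{V+\delta^2/4}\;\|\sqrt{p_\delta}-\sqrt{p_0}\|_2 .
\]
The last norm is at most $\sqrt n$ times the left side of \eqref{eq:hell}. With $s=1/n$ we obtain
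\[
V/r_n^2\ge(1+2\rho_n^{1/4}b^{-1/2})^{-2}-b^2/4 .
\]
Take $b=1/4$ and $b=\rho_n^{1/10}$ in turn. \qed

\subsection{Additional lemmas}\label{sec:add}

\begin{lemma}\label{lem:event}
For a universal $C_0$ and all $1/n\le\sigma\le s\le1$, we have $P(\cE(\sigma,s))\ge1-Ce^{-n\sigma}$. On this event, for all $\theta$ and $C\sigma\le u\le1$,
\[
|Q_\theta(u)-R(u)|\le|\theta|+Cm(u)\sqrt{\sigma/u}\,\log(e+u/\sigma).
\]
\end{lemma}

\begin{proof}
Set $Z^\pm=0$ on $[2,\infty)$. For integers $0\le j<k$, let $x=n\sigma+3\log k$. By Bernstein's inequality, outside an event of probability $4e^{-x}$,
\[
|Z^\pm(k\sigma)-Z^\pm(j\sigma)|\le\sqrt{(k-j)\sigma x/n}+x/n\le C\sigma\sqrt{k-j}\,\log(ek).
\]
These probabilities sum to at most $Ce^{-n\sigma}$. Since $Z^\pm(u)+u/2$ is non-decreasing, \eqref{eq:E1} follows by passing to neighboring grid points.

The variables $U_i=S(|X_i|)$ are uniform on $(0,1)$. By \eqref{eq:m}, $(|X_i|-R(s))_+\le m(s)\log_+(s/U_i)$. As $E\exp\{\frac12\log_+(s/U_i)\}=1+s$, Markov's inequality shows that \eqref{eq:E2} fails with probability at most $e^{-ns}$. Bernstein's inequality, with $|\varphi_s|\le\sqrt{I(s)/s}$, shows that \eqref{eq:E3} fails with probability at most $2e^{-n\sigma}$.

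For the last claim, $|Q_\theta-Q_0|\le|\theta|$, so we may take $\theta=0$. Let $\delta=C'\sqrt{\sigma/u}\log(e+u/\sigma)$ with $C'$ large. Then $\delta\le1/2$ for $u\ge C\sigma$. By \eqref{eq:E1}, fewer than $nu$ of the $|X_i|$ exceed $R(u-\delta u)$. Likewise, if $u+\delta u\le1$, at least $nu$ of them exceed $R(u+\delta u)$. Hence $R((u+\delta u)\wedge1)\le Q_0(u)\le R(u-\delta u)$, and so $|Q_0(u)-R(u)|\le2\delta m(u)$.
\end{proof}

\begin{lemma}\label{lem:int}
Let $0<s\le1$, and suppose that $K\in\cJ$ satisfies \eqref{eq:stab}. With $\Gamma(s)=\rho(s)^\gamma\sqrt{sI(s)}$, the following hold.
\begin{enumerate}
\item[(A)] $\int\sqrt{su}\,(s/u)^{2\gamma}\,\nu_{K^s}(du)\le C\Gamma(s)$.
\item[(B)] Let $U$ be a Borel function with $U(0)=0$ and $|U(w)-U(v)|\le\sqrt{s(w-v+s)}\log(e+w/s)$ for $0\le v\le w\le1$. Then $|\int U\,d(\nu_{K^s}-\nu_{J^s})|\le C\Gamma(s)$.
\item[(C)] $|\int_0^1((K^s)')^2-I(s)|\le C\rho(s)^\gamma I(s)$.
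\end{enumerate}
\end{lemma}

\begin{proof}
(A) For $u=2^js\le1$, \eqref{eq:rep} and \eqref{eq:J} give
\[
\nu_{K^s}([u,1])\le CJ(u)/u\le C\sqrt{I(s)/u}\,\{2^j\rho(s)\}^\gamma .
\]
So $[u,2u)$ contributes at most $C2^{-\gamma j}\Gamma(s)$ to the integral. Sum over $j\ge0$.

(B) Let $N=\lfloor s^{-1/54}\rfloor$ and $u_k=(k/N)^{54}$ for $0\le k\le N$. For $k\ge1$, up to universal factors, $u_k$ is $sk^{54}$ and $u_k-u_{k-1}$ is $u_k/k\ge s$. The oscillation of $U$ on $[u_{k-1},u_k]$ is therefore at most $C\sqrt{su_k/k}\,\log(ek)$.

Let $\tilde U$ interpolate $U$ linearly at the points $u_k$. For $u\ge s$,
\[
|U-\tilde U|(u)\le C\sqrt{su}\,(s/u)^{1/108}\log(eu/s)\le C\sqrt{su}\,(s/u)^{2\gamma}.
\]
By (A), applied to $K$ and to $J$, we may replace $U$ by $\tilde U$. On $[u_{k-1},u_k]$, the slope of $\tilde U$ has modulus at most $C\sqrt{sk/u_k}\,\log(ek)$. At both endpoints, $|K^s-J^s|\le Ck^{-2}J(u_k)$ by \eqref{eq:stab}. Using \eqref{eq:J} with $\beta=\gamma$, we get
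\[
\Big|\int\tilde U\,d(\nu_{K^s}-\nu_{J^s})\Big|=\Big|\int_0^1\tilde U'\,(K^s-J^s)'\Big|\le C\Gamma(s)\sum_{k\ge1}k^{-3/2+54\gamma}\log(ek).
\]
The series converges because $54\gamma<1/2$.

(C) By \eqref{eq:sym}, the difference equals $\int(K-J)\,d(\nu_{K^s}+\nu_{J^s})$. On $[s,1]$ we have $|K-J|\le C(s/u)^{1/27}\sqrt{uI(s)}$. Now apply (A) to $K$ and to $J$.
\end{proof}

\end{document}
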